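\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\kl}{\operatorname{kl}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\hsep}{h_{\mathsf{sep}}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\F}{\mathrm F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Sum-of-Squares Relaxations on the Sphere\\ Beyond the Square-Root Barrier}
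\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We improve the exponent of the dimension in convergence bounds for the sum-of-squares (SoS) hierarchy on three problems over the unit sphere.
\begin{itemize}
\item For Best Separable State in local dimension $n$, degree $4n^{2/\kl(c\|s)}$ distinguishes value at least $c$ from value at most $s$. Here $\kl$ is the binary relative entropy in bits. For $c=1$ the degree is $4n^{2/\log_2(1/s)}$. This beats the $O(\sqrt n)$ bound of Jeronimo, Wu and Xu for every constant $s<1/16$, and the exponent tends to zero with $s$. For $s=n^{-\delta}$ it gives polynomial time, where the previous bound was $n^{O(n^{(1-\delta)/2})}$.
\item For polynomials of degree $d$, constant-degree SoS has approximation ratio $O_d(n^{3(d-2)/8+\eps})$. The previous polynomial-time ratio was $n^{(d-2)/2}$, up to logarithmic factors.
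\item For the matrix $2\to4$ norm, constant-degree SoS has approximation ratio $n^{1/16+\eps}$.
\end{itemize}
All three results use the multiplicativity of the injective norm of a tensor paired with its conjugate, of which we include a proof.
\end{abstract}

\section{Introduction}

The Best Separable State problem (BSS) asks for
\[
 \hsep(M)=\max_{\|x\|=\|y\|=1}\langle x\otimes y,\,M(x\otimes y)\rangle ,
\]
where $0\preceq M\preceq I$ acts on $\C^n\otimes\C^n$. In the gap version, $(c,s)$-BSS, one must distinguish $\hsep(M)\ge c$ from $\hsep(M)\le s$. The SoS relaxation of degree $k$ runs in time $n^{O(k)}$, and the question is how large $k$ must be. For constant $c$ and $s$, the known analyses need $k$ of order at least $\sqrt n$, however wide the gap. We show that the exponent $1/2$ can be made arbitrarily small by taking $s$ to be a small enough constant.

\paragraph{Background.}
Barak, Kothari and Steurer~\cite{BKS17} solved $(1,1-\eps)$-BSS with degree $\widetilde O(\sqrt n/\eps^2)$. Jeronimo, Wu and Xu~\cite{JWX} reduced the degree to $O(\sqrt{n/\eps})$ by their argmax principle. In a companion paper~\cite{JWXb} they handled imperfect completeness at level $O(\sqrt n/(c-s))$. Anderson, Hopkins and Rajaraman~\cite{AHR} independently obtained $O(\sqrt{n/\eps})$, and solved $(1,q/n)$-BSS in time $n^{O(\sqrt q)}$. They asked whether the $\sqrt n$ can be reduced. The known hardness at constant gap is only quasi-polynomial~\cite{HM13}.

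A similar square root appears in general polynomial optimization. For degree-$d$ forms, SoS of degree $k$ has ratio $O_d((n/k)^{d/2-1})$~\cite{BGGLT,JWX}. For constant $k$ this is the ratio of the earlier polynomial-time algorithms~\cite{HLZ10,So11}, up to logarithmic factors. Random tensors only force an SoS gap of about $n^{(d-2)/4}$~\cite{HKPRSS}. For the $2\to q$ norm, polynomially better ratios were recently obtained by Hopkins and Tiegel~\cite{HT26}.

\subsection{Our results and techniques}

We use the standard SoS relaxations. Our analysis compares them with the \emph{paired norm} of a tensor $A$ of order $d$, defined by
\begin{equation}\label{eq:Lambda}
 \Lambda(A)^2=\max_{\|X_j\|_\F\le1}\bigl|\langle A,(X_1\otimes\cdots\otimes X_d)A\rangle\bigr| .
\end{equation}
Unlike the injective norm, $\Lambda$ is multiplicative under tensor products (Theorem~\ref{thm:mult}). A bound on one copy of the objective therefore controls its action on moment tensors of every order.

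Multiplicativity under conjugate pairing is the subject of the recent preprint~\cite{Conj}, and~\cite{CEMI} concerns a closely related entropic statement. We have not seen the exact statements or the proofs in these papers. Theorem~\ref{thm:mult} was prompted by the title of~\cite{Conj}. We claim no priority for it, or for its direct consequences Corollary~\ref{cor:rep} and Lemma~\ref{lem:MI}, and we prove all three in full. Our contribution is the following convergence theorems.

\paragraph{Best Separable State.}
Logarithms are in base two, and $\kl(c\|s)=c\log\frac cs+(1-c)\log\frac{1-c}{1-s}$.

\begin{theorem}[BSS convergence]\label{thm:bss}
For all $0<s<c\le1$, SoS of degree at most $4n^{2/\kl(c\|s)}$ decides $(c,s)$-BSS.
\end{theorem}

The table compares this degree with the earlier bounds. All of $c,s,\gamma,\delta$ are constants.
\begin{center}
\begin{tabular}{lll}
\hline
Gap & Previous degree & Theorem~\ref{thm:bss}\\ \hline
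$1$ versus $s<1/16$ & $O(\sqrt n)$~\cite{JWX,AHR} & $4n^{2/\log(1/s)}$\\
$c$ versus $s\le 2^{-(1+2/\gamma)/c}$ & $O(\sqrt n)$~\cite{JWXb} & $4n^{\gamma}$\\
$1$ versus $n^{-\delta}$ & $O(n^{(1-\delta)/2})$~\cite{AHR} & $4\cdot2^{2/\delta}$\\ \hline
\end{tabular}
\end{center}
For the real version of BSS used in~\cite{JWX}, replace $s$ by $2s$ (Remark~\ref{rem:real}).

The proof counts entropy across scales. A pseudo-expectation of degree $4K$ defines a quantum state on $K$ copies of $x$ and $K$ copies of $y$. Merge these copies along a binary tree. Suppose the relaxation has value $c$ while $\hsep(M)\le s$. Then multiplicativity shows that every level of the tree costs $K\kl(c\|s)$ bits of entropy. There are $\log(2K)$ levels, and only $2K\log n$ bits are available.

\emph{Tightness.} The proof uses only the existence of a symmetric extension. For that relaxation, the exponent $2/\log(1/s)$ is optimal within a factor of four at $s=2^{-r}$ (Proposition~\ref{prop:tight}).

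\paragraph{General polynomial optimization.}
Write $\|f\|_{\mathbb S}=\max_{\|x\|=1}|f(x)|$ for a polynomial $f$ on $\R^n$.

\begin{theorem}[Degree-$d$ polynomials]\label{thm:poly}
For every $d\ge3$ and $\eps>0$ there is a constant $\ell$ with the following property. For every homogeneous $f$ of degree $d$ and every degree-$\ell$ pseudo-expectation on the unit sphere of $\R^n$,
\[
 |\pE f|\le O_d\bigl(n^{3(d-2)/8+\eps}\bigr)\,\|f\|_{\mathbb S}.
\]
\end{theorem}

The bound of~\cite{BGGLT,JWX} needs degree about $n^{1/4}$ to reach this ratio. Nonhomogeneous polynomials reduce to homogeneous ones by separating the even and odd parts, as in~\cite{JWX}.

\paragraph{Approximating $2\to q$ norms.}
For the tensor of the $2\to q$ problem, $\Lambda$ equals the optimum. This gives a better ratio.

\begin{theorem}[$2\to q$ norms]\label{thm:norm}
For every even $q\ge4$ and $\eps>0$, constant-degree SoS approximates the $2\to q$ norm of a real matrix with $n$ columns within a factor $n^{1/8-1/(4q)+\eps}$.
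\end{theorem}

\subsection{Summary and future directions}

The statement one would most like is degree $n^{o(1)}$ for every constant gap. We do not prove it: for $(1,s)$-BSS with $s\ge1/16$, Theorem~\ref{thm:bss} does not improve on~\cite{JWX}. Proposition~\ref{prop:tight} shows that symmetric extensions alone cannot achieve it. A second question is whether the exponent $3(d-2)/8$ can be lowered to $(d-2)/4$. Finally, our algorithms estimate the optimum, and we do not give an efficient rounding.

\subsection{Organization}

Section~\ref{sec:prelim} collects notation and standard facts. Section~\ref{sec:mult} proves multiplicativity. Sections~\ref{sec:bss}, \ref{sec:poly} and~\ref{sec:norm} prove the three theorems above. The appendix contains two entropy inequalities.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and tensor norms}

All spaces are finite-dimensional, and $n\ge2$. For $A\in V_1\otimes\cdots\otimes V_d$, let $\|A\|_\inj$ be the maximum of $|\langle A,x_1\otimes\cdots\otimes x_d\rangle|$ over complex unit vectors. If $B\in V_1'\otimes\cdots\otimes V_d'$, then $A\boxtimes B$ denotes $A\otimes B$ viewed as a tensor of order $d$ with factors $V_j\otimes V_j'$. From~\eqref{eq:Lambda},
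\[
 \Lambda(A)^2=\|A\boxtimes\bar A\|_\inj,\qquad
 \|A\|_\inj\le\Lambda(A)=\Lambda(\bar A)\le\|A\|_2,\qquad
 \Lambda(A\boxtimes B)\ge\Lambda(A)\Lambda(B).
\]

\begin{lemma}[Splitting]\label{lem:split}
Let $\psi_j\in V_j\otimes V_j'$ have norm at most one and marginal $\rho_j$ on $V_j$. Then
\[
 \Bigl|\Bigl\langle A\boxtimes B,\bigotimes_j\psi_j\Bigr\rangle\Bigr|
 \le\Bigl\langle A,\Bigl(\bigotimes_j\rho_j^{1/2}\Bigr)A\Bigr\rangle^{1/2}\Lambda(B).
\]
In particular $\|A\boxtimes B\|_\inj\le\Lambda(A)\Lambda(B)$, and the maximum in~\eqref{eq:Lambda} is attained with all $X_j\succeq0$.
\end{lemma}

\begin{proof}
View $\psi_j$ as a matrix $\Psi_j$, so that $\rho_j=\Psi_j\Psi_j^*$. The singular value decomposition gives $\Psi_j=\rho_j^{1/4}U_j(\Psi_j^*\Psi_j)^{1/4}$ with $U_j$ a contraction. The left side equals $|\langle A,(\bigotimes_j\Psi_j)\bar B\rangle|$. Apply Cauchy--Schwarz and use $\|(\Psi_j^*\Psi_j)^{1/2}\|_\F\le1$. For the last claim take $B=\bar A$.
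\end{proof}

\subsection{Quantum entropy}

We write $H$ for von Neumann entropy, $I$ for mutual information and $D$ for relative entropy. We use the chain rule, data processing and Pinsker's inequality freely. For a set $S$ of systems and a classical variable $Z$, the conditional total correlation is
\[
 \TC(S|Z)=\sum_{i\in S}H(i|Z)-H(S|Z).
\]
It is the average over $Z$ of the relative entropy between the state on $S$ and the product of its one-site marginals.

\begin{fact}[Continuity~\cite{AF04}]\label{fact:AF}
For fixed $\dim Q$, the conditional entropy $H(Q|R)$ is uniformly continuous in trace norm, with a modulus independent of $R$.
\end{fact}

\begin{fact}[Substate theorem~\cite{JRS,JN12}]\label{fact:sub}
For each $\delta>0$ there is $C_\delta$ with the following property. Let $\psi$ be a unit vector on $SR$ and $\tau$ a state on $S$ with $D(\psi_S\|\tau)\le\Delta$. Then some vector $\psi'$ on $SR$ satisfies
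\[
 \|\psi'\|\le1,\qquad\|\psi-\psi'\|\le\delta,\qquad\psi'_S\preceq2^{C_\delta(\Delta+1)}\tau .
\]
\end{fact}

The cited theorem produces the marginal. To obtain the vector, apply Uhlmann's theorem in an enlargement of $R$ and project back onto $R$.

\begin{fact}[Trace inequalities~\cite{Bha97,Car10}]\label{fact:GT}
For Hermitian $P,Q$ and every state $\rho$,
\[
 \log\Tr\bigl[(2^P2^Q)^2\bigr]\ \ge\ \log\Tr2^{2P+2Q}\ \ge\ \Tr\rho(2P+2Q)+H(\rho).
\]
\end{fact}

The first inequality is a form of Golden--Thompson, and the second is the Gibbs variational principle.

\subsection{Sum-of-squares and pseudo-expectations}

A degree-$\ell$ pseudo-expectation is a linear functional $\pE$ on real polynomials of degree at most $\ell$, with $\pE1=1$ and $\pE p^2\ge0$. It is \emph{on the sphere} if it vanishes on the multiples of $\|x\|^2-1$. Complex variables are split into real and imaginary parts. Within the degree bound, polynomial vectors satisfy $(\pE\langle u,v\rangle)^2\le\pE\|u\|^2\,\pE\|v\|^2$. The product $\pE\otimes\pE$, on two copies of the variables, is again a pseudo-expectation.

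\section{Multiplicativity of the paired norm}\label{sec:mult}

\begin{theorem}\label{thm:mult}
For tensors $A$ and $B$ of the same order, $\Lambda(A\boxtimes B)=\Lambda(A)\Lambda(B)$.
\end{theorem}

The proof takes exact maximizers for a large tensor power. On a suitable sparse set of copies, their marginals are nearly products after a small amount of conditioning. Lemma~\ref{lem:split} then separates that set from the other copies.

\subsection{Sparse subsets are nearly product}

The conditioning argument follows global correlation rounding~\cite{BRS11,BH13}. The additional point is to control a constant fraction of all sites jointly.

Fix a measurement $\{E_z\}_{z\in[n^2]}$ on $\C^n$ whose elements form a basis of the Hermitian matrices. Write $Z_Q$ for its outcome on a site $Q$, and $Z_T$ for the outcomes on a set $T$ of sites. Let $\cD_\lambda(\xi)=\lambda\xi+(1-\lambda)\Tr(\xi)I/n$ be the depolarizing channel. The next two lemmas are proved in Appendix~\ref{app}. Their constants do not depend on the system $R$.

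\begin{lemma}\label{lem:IC}
For each $\gamma>0$ there is $C_1=C_1(n,\gamma)$ such that $I(Q:R)\le\gamma+C_1I(Z_Q:R)$ for every state on $QR$.
\end{lemma}

\begin{lemma}\label{lem:compare}
For each $\lambda\in[1/2,1)$ there is $C_2=C_2(n,\lambda)\ge1$ such that
\[
 I(W:\cD_\lambda Q\,|\,R)\le C_2\,I(W:Z_Q\,|\,R)
\]
for every state on $WQR$ in which $W$ is classical.
\end{lemma}

\begin{proposition}\label{prop:sparse}
For all $n,d$ and $\eps>0$ there is $p_0>0$ with the following property. For any $m$ and any states $\rho_1,\dots,\rho_d$ on $(\C^n)^{\otimes m}$, there are disjoint $S,T\subseteq[m]$ with
\[
 |S|\ge p_0m,\qquad |T|+\sum_{j=1}^d\TC(S|Z_T)_{\rho_j}\le\eps|S| .
\]
\end{proposition}

\begin{proof}
Put $\gamma=\eps/(4d+4)$. By Fact~\ref{fact:AF}, choose $\lambda\in[1/2,1)$ so that applying $\cD=\cD_\lambda$ to one site changes the entropy of any state by at most $\gamma$.

The channel $\cD$ does not decrease one-site entropies. Hence, for each state and all disjoint $S,T$,
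\begin{align}
 \TC(S|Z_T)&\le\gamma|S|+\TC(\cD S|Z_T)\notag\\
 &\le\gamma|S|+\sum_{i\in S}I\bigl(i:\cD(S\setminus i)\,\big|\,Z_T\bigr)\notag\\
 &\le2\gamma|S|+C_1\sum_{i\in S}I\bigl(Z_i:\cD(S\setminus i)\,\big|\,Z_T\bigr).\label{eq:TC}
\end{align}
The second line uses the chain rule and data processing. The third applies Lemma~\ref{lem:IC} for each value of $Z_T$.

For $q\in[0,1]$, let $T_q$ contain each site independently with probability $q$, and set
\[
 \phi(q)=\frac1m\sum_{j=1}^d\sum_{i=1}^m\E\,I(Z_i:Z_{T_q\setminus i})_{\rho_j}\ \in[0,2d\log n].
\]
Suppose $q+C_2p\le1$. Independently place each site in $S$ with probability $p$, in $T$ with probability $q$, and in neither otherwise. We claim that for every state and every $i$,
\begin{equation}\label{eq:hybrid}
 \E\,I\bigl(Z_i:\cD(S\setminus i),Z_{T\setminus i}\bigr)\le\E\,I\bigl(Z_i:Z_{T_{q+C_2p}\setminus i}\bigr).
\end{equation}
To see this, change the rule at one site $i'\ne i$ at a time. Fix the random choices at the other sites, and let $R$ be everything they reveal. Averaged over the choice at $i'$, the mutual information is
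\[
 I(Z_i:R)+p\,I(Z_i:\cD i'|R)+q\,I(Z_i:Z_{i'}|R).
\]
By Lemma~\ref{lem:compare} this is at most $I(Z_i:R)+(q+C_2p)I(Z_i:Z_{i'}|R)$, which is the average under the new rule. This proves~\eqref{eq:hybrid}.

The event $i\in S$ is independent of the choices at the other sites. So~\eqref{eq:TC}, \eqref{eq:hybrid} and the chain rule give
\[
 \E\sum_j\TC(S|Z_T)_{\rho_j}\le pm\Bigl(2d\gamma+C_1\bigl[\phi(q+C_2p)-\phi(q)\bigr]\Bigr).
\]

Take $p=q/\gamma$, so that $q+C_2p=\kappa q$ with $\kappa=1+C_2/\gamma$. Let $J=\lceil2dC_1\log n/\gamma\rceil$. By telescoping, some $q\in\{\kappa^{-1},\dots,\kappa^{-J}\}$ has $C_1[\phi(\kappa q)-\phi(q)]\le\gamma$. For this $q$,
\[
 \E\Bigl[\eps|S|-|T|-\sum_j\TC(S|Z_T)_{\rho_j}\Bigr]\ge pm\bigl(\eps-(2d+2)\gamma\bigr)=\frac{\eps pm}2 .
\]
Choose $S,T$ achieving at least this value. Then the required inequality holds, and $|S|\ge pm/2$. We may take $p_0=\kappa^{-J}/(2\gamma)$.
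\end{proof}

\subsection{Proof of multiplicativity}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
We first treat powers of one nonzero tensor $A$. Pad every factor to dimension $n$ and scale so that $\Lambda(A)=1$. By supermultiplicativity,
\[
 \mu=\lim_m\Lambda(A^{\boxtimes m})^{1/m}=\sup_m\Lambda(A^{\boxtimes m})^{1/m}\in[1,\|A\|_2].
\]
We must show that $\mu=1$.

Let $G=(A\boxtimes\bar A)^{\boxtimes m}$, a product over $2m$ sites. For $S\subseteq[2m]$, let $G_S$ be the product over the sites in $S$. Up to reordering, $G_S\boxtimes\overline{G_S}$ is $(A\boxtimes\bar A)^{\boxtimes|S|}$. Thus
\[
 \Lambda(G_S)\le\mu^{|S|},\qquad\|G\|_\inj=\mu^{2m}2^{-o(m)}.
\]
Let $\psi_1,\dots,\psi_d$ be unit vectors attaining $\|G\|_\inj$. Fix $\eps>0$, and apply Proposition~\ref{prop:sparse} to these vectors to obtain $S$ and $T$. Below, constants in $O(\cdot)$ depend only on $n$ and $d$.

\paragraph{Approximating the maximizers.}
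Fix $j$, write $\psi=\psi_j$, and put $\delta=1/(4d)$. For an outcome $z$ on $T$ with measurement operator $E_z$, write $E_z^{1/2}\psi=\sqrt{p_z}\,\psi_z$ with $\psi_z$ a unit vector. Let $\tau_z$ be the product of the one-site marginals of $\psi_z$ on $S$. Then
\[
 \sum_zp_zD\bigl((\psi_z)_S\,\|\,\tau_z\bigr)\le\eps|S| .
\]
The outcomes with relative entropy above $\eps|S|/\delta^2$ have total probability at most $\delta^2$. Set $\psi_z'=0$ for these. For the others, take $\psi'_z$ from Fact~\ref{fact:sub}. Define
\[
 \psi'=\sum_z\sqrt{p_z}\,E_z^{1/2}\psi_z' .
\]
The map $(\xi_z)_z\mapsto\sum_zE_z^{1/2}\xi_z$ is the adjoint of an isometry, and it sends $(\sqrt{p_z}\psi_z)_z$ to $\psi$. Therefore $\|\psi'\|\le1$ and $\|\psi-\psi'\|\le2\delta$.

The sum defining $\psi'$ has at most $n^{2|T|}\le n^{2\eps|S|}$ terms. Each term has norm at most one. Its marginal on $S$ is at most $2^{O(\eps|S|+1)}\tau_z$, because $E_z^{1/2}$ is a contraction acting outside $S$.

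\paragraph{Splitting off the sparse set.}
Replace the $\psi_j$ by the $\psi_j'$ one at a time. Each replacement changes the value by at most $2\delta\|G\|_\inj$, so
\[
 \Bigl|\Bigl\langle G,\bigotimes_j\psi_j'\Bigr\rangle\Bigr|\ge\tfrac12\|G\|_\inj .
\]
Expand the $d$ sums and apply Lemma~\ref{lem:split} to each term, with $G=G_S\boxtimes G_{S^c}$. The square root is operator monotone, so each marginal may be replaced by its upper bound. For product states $\tau_1,\dots,\tau_d$, the quantity $\langle G_S,(\bigotimes_j\tau_j^{1/2})G_S\rangle$ factors over the sites, and each factor is at most $\Lambda(A)^2=1$. We obtain
\[
 \tfrac12\,\mu^{2m}2^{-o(m)}\le2^{O(\eps|S|+1)}\mu^{2m-|S|}.
\]
Take logarithms, divide by $|S|\ge2p_0m$, and let $m\to\infty$. This gives $\log\mu\le O(\eps)$. Since $\eps$ was arbitrary, $\mu=1$.

\paragraph{Distinct tensors.}
We now know that $\Lambda(A\boxtimes\bar A)=\Lambda(A^{\boxtimes2})=\Lambda(A)^2$ for every $A$. By Lemma~\ref{lem:split},
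\[
 \Lambda(A\boxtimes B)^2=\|(A\boxtimes\bar A)\boxtimes(B\boxtimes\bar B)\|_\inj\le\Lambda(A)^2\Lambda(B)^2.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:rep}
Let $G_i\succeq0$ act on $X_iY_i$ for $i\in[r]$, and put $G=\bigotimes_iG_i$. Let $\sigma$ and $\tau$ be states on $X_1\cdots X_r$ and $Y_1\cdots Y_r$, and put $N=(\sigma\otimes\tau)^{1/2}$. Then
\[
 \Tr(GNGN)\le\prod_{i=1}^r\hsep(G_i^2).
\]
In particular, $\hsep(M^{\otimes r})\le\hsep(M)^{r/2}$ whenever $0\preceq M\preceq I$.
\end{corollary}

\begin{proof}
For $G\succeq0$ on $XY$, let $A_G\in X\otimes Y\otimes\overline{XY}$ be the vectorization of $G^{1/2}$, a tensor of order three. Maximizing over the third matrix in~\eqref{eq:Lambda} gives
\[
 \Lambda(A_G)^4=\max_{\sigma,\tau}\|G^{1/2}NG^{1/2}\|_\F^2=\max_{\sigma,\tau}\Tr(GNGN)\le\max_{\sigma,\tau}\Tr(G^2N^2)=\hsep(G^2).
\]
Now use $A_{\otimes_iG_i}=\boxtimes_iA_{G_i}$ and Theorem~\ref{thm:mult}. For the last claim, take $\sigma,\tau$ pure and use $M^2\preceq M$.
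\end{proof}

\section{Best Separable State with arbitrary completeness}\label{sec:bss}

\subsection{Decision algorithm}

Given $0<s<c\le1$, set
\begin{equation}\label{eq:K}
 L=\Bigl\lfloor\frac{2\log n}{\kl(c\|s)}\Bigr\rfloor,\qquad K=2^L\le n^{2/\kl(c\|s)}.
\end{equation}
Maximize $\pE\langle x\otimes y,M(x\otimes y)\rangle$ over degree-$4K$ pseudo-expectations satisfying $\|x\|^2=\|y\|^2=1$. Answer Yes if the maximum is at least $c$, and No otherwise. In the real-arithmetic SDP model this takes time $n^{O(K)}$.

\subsection{Soundness analysis}

The first step bounds the mutual information needed to pass many tests across one cut.

\begin{lemma}\label{lem:MI}
For $i\in[r]$, let $0\preceq M_i\preceq I$ act on $X_iY_i$ and satisfy $\hsep(M_i)\le s$. If a state $\rho$ satisfies $\Tr(M_i\rho)\ge c>s$ for all $i$, then
\[
 I(X_1\cdots X_r:Y_1\cdots Y_r)_\rho\ge r\kl(c\|s).
\]
\end{lemma}

\begin{proof}
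Write $X$ and $Y$ for the two sides. Fix $\lambda\ge0$ and let $G_i=2^{\lambda M_i/2}$. By convexity, $G_i^2\preceq I+(2^\lambda-1)M_i$, so $\hsep(G_i^2)\le1+(2^\lambda-1)s$.

For any $\rho\succ0$, apply Corollary~\ref{cor:rep} with $N=(\rho_X\otimes\rho_Y)^{1/2}$. Then apply Fact~\ref{fact:GT} with $P=\log G$ and $Q=\log N$. This gives
\[
 r\log\bigl(1+(2^\lambda-1)s\bigr)\ge\log\Tr(GNGN)\ge\lambda\sum_i\Tr(M_i\rho)-I(X:Y)_\rho .
\]
The inequality between the outer terms extends to all states by continuity. Finally,
\[
 \sup_{\lambda\ge0}\bigl[\lambda c-\log(1+(2^\lambda-1)s)\bigr]=\kl(c\|s).\qedhere
\]
\end{proof}

The second step sums this bound over all dyadic scales.

\begin{theorem}[Monogamy across scales]\label{thm:mono}
Let $K=2^L$, and let $\rho$ be a state on $n$-dimensional systems $X_1,\dots,X_K,Y_1,\dots,Y_K$. Suppose that $0\preceq M\preceq I$, $\hsep(M)\le s<c$, and $\Tr(M\rho_{X_iY_j})\ge c$ for all $i,j$. Then
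\[
 (L+1)\kl(c\|s)\le2\log n .
\]
\end{theorem}

\begin{proof}
For $0\le t\le L$, divide $[K]$ into consecutive blocks of length $2^t$. Let $\Sigma_t$ be the sum, over these blocks, of the entropy of the systems $X_iY_i$ with $i$ in the block. Lemma~\ref{lem:MI} with $r=1$ gives $I(X_i:Y_i)\ge\kl(c\|s)$. Hence
\[
 \Sigma_0\le2K\log n-K\kl(c\|s).
\]

Consider two blocks of length $2^t$ that merge at the next scale. Match the $X$ systems of the first with the $Y$ systems of the second, and the $Y$ systems of the first with the $X$ systems of the second. This gives $2^{t+1}$ disjoint tests across the cut. Each is $M$, possibly with its two factors exchanged. By Lemma~\ref{lem:MI}, the two blocks have mutual information at least $2^{t+1}\kl(c\|s)$.

There are $K/2^{t+1}$ such pairs of blocks, so $\Sigma_{t+1}\le\Sigma_t-K\kl(c\|s)$. Therefore
\[
 0\le\Sigma_L\le2K\log n-(L+1)K\kl(c\|s).\qedhere
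\]
\end{proof}

\subsection{Algorithmic consequence}

\begin{proof}[Proof of Theorem~\ref{thm:bss}]
If $\hsep(M)\ge c$, evaluation at an optimal pair $(x,y)$ shows that the algorithm answers Yes.

Suppose that $\hsep(M)\le s$ and that some feasible $\pE$ has value at least $c$. Put
\[
 \rho=\pE\bigl[(xx^*)^{\otimes K}\otimes(yy^*)^{\otimes K}\bigr].
\]
This matrix is positive semidefinite, since $\langle w,\rho w\rangle=\pE|\langle w,x^{\otimes K}\otimes y^{\otimes K}\rangle|^2$. The sphere constraints give $\Tr\rho=1$ and $\rho_{X_iY_j}=\pE[xx^*\otimes yy^*]$ for all $i,j$. Theorem~\ref{thm:mono} now contradicts the choice of $L$ in~\eqref{eq:K}.
\end{proof}

\begin{remark}[Real vectors]\label{rem:real}
Let $M$ be real, and let $\hsep^{\R}(M)$ be its maximum over real unit vectors. For complex states $\sigma,\tau$,
\[
 \Tr M(\sigma\otimes\tau)\le\Tr M\bigl(\sigma\otimes(\tau+\bar\tau)\bigr)=2\Tr M(\operatorname{Re}\sigma\otimes\operatorname{Re}\tau)\le2\hsep^{\R}(M).
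\]
So Theorem~\ref{thm:bss} holds over the reals with $2s$ in place of $s$, provided $2s<c$. It applies in particular to the feasibility relaxation of~\cite{JWX}, whose solutions have value one.
\end{remark}

\subsection{Tightness of the exponent}

The standard antisymmetric example~\cite{CSW12} shows that Theorem~\ref{thm:mono} has the right form.

\begin{proposition}\label{prop:tight}
Let $r,K\ge1$ and $n=(2K)^{2r}$. There are a projector $M$ with $\hsep(M)\le2^{-r}$ and a state $\rho$ on $\operatorname{Sym}^K(\C^n)\otimes\operatorname{Sym}^K(\C^n)$ such that $\Tr(M\rho_{X_iY_j})=1$ for all $i,j$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the antisymmetric projector on $\C^{2K}\otimes\C^{2K}$, and put $M=\Pi^{\otimes2r}$. Since $\hsep(\Pi)=1/2$, Corollary~\ref{cor:rep} gives $\hsep(M)\le2^{-r}$. Take $2r$ copies of the totally antisymmetric unit vector in $(\C^{2K})^{\otimes2K}$, grouped into $2K$ sites. The product is symmetric because $2r$ is even, and every two-site marginal lies in the range of $M$.
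\end{proof}

Thus, at $s=2^{-r}$, symmetric extensions of level $\frac12n^{1/(2\log(1/s))}$ do not suffice. This is not a lower bound for the full SoS hierarchy, because the example does not have positive partial transpose.

There is also a conditional limit for arbitrary algorithms. By Corollary~\ref{cor:rep}, repetition reduces $(1,s)$-BSS in dimension $n$ to $(1,s^{r/2})$-BSS in dimension $n^r$. An exponent $o(1/\log(1/s))$ as $s\to0$ would therefore solve $(1,s)$-BSS in time $\exp(n^\gamma)$ for every $s<1$ and every $\gamma>0$.

\section{SoS approximation for degree-\texorpdfstring{$d$}{d} polynomials}\label{sec:poly}

\subsection{Moment norms}

Tensors in this section are real, and $\pE$ is on the sphere. A polynomial vector $y(x)$ is \emph{unit} if $\|y\|^2=1$ modulo the sphere constraint. For a polynomial vector $u$ and a power of two $k$, define
\[
 |u|_k=\bigl\|\pE u^{\otimes k}\bigr\|_2^{1/k},
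 \qquad\text{so that}\qquad
 |u|_k^{2k}=(\pE\otimes\pE)\langle u(x),u(x')\rangle^k .
\]
For powers of two $j$ and $k$, the definition and Cauchy--Schwarz for $\pE\otimes\pE$ give
\begin{equation}\label{eq:moment}
 |u|_k\le|u|_{2k},\qquad|u\otimes w|_k\le|u|_{2k}|w|_{2k},\qquad|u^{\otimes j}|_k=|u|_{jk}^{\,j}.
\end{equation}

\subsection{Soundness analysis}

We use induction on the number of unit arguments of a multilinear form. Two unit arguments cost nothing, and each further one costs a factor $N^{1/8}$, where $N$ is the dimension. An argument measured in a moment norm costs $N^{1/4}$.

\begin{proposition}\label{prop:ind}
For integers $a,r\ge0$ and $\eps>0$, there are a power of two $k$ and an integer $\ell$ with the following property. Let $A$ be a multilinear form on $(\R^N)^{a+r+2}$. Let $u_1,\dots,u_a$ and $y_1,\dots,y_{r+2}$ be polynomial vectors of degree at most $e$, with every $y_i$ unit. If $\pE$ has degree at least $\ell e$, then
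\[
 \bigl|\pE A(u_1,\dots,u_a,y_1,\dots,y_{r+2})\bigr|\le N^{a/4+r/8+\eps}\,\Lambda(A)\prod_{i=1}^a|u_i|_k .
\]
\end{proposition}

\begin{proof}
We use induction on $r$, for all $a$ at once. Every polynomial below has degree at most $e$ times a constant depending on $a,r,\eps$, and this determines $\ell$.

\paragraph{The case $r=0$.}
Choose a power of two $t\ge\max\{4,1/\eps\}$. Put $U=u_1\otimes\cdots\otimes u_a$. Write the matrix $A(u_1,\dots,u_a,\cdot,\cdot)$ as $B=\sum_IU_IA_I$, and put $P=B^\top B$. Repeated Cauchy--Schwarz gives
\[
 \bigl(\pE\,y_1^\top By_2\bigr)^t\le\bigl(\pE\,y_2^\top Py_2\bigr)^{t/2}\le\pE\|P^{t/4}y_2\|^2\le\pE\Tr P^{t/2}.
\]
The last step holds because $\|C\|_\F^2\|y\|^2-\|Cy\|^2$ is a sum of squares in the entries of $C$ and $y$.

Now $\Tr P^{t/2}=\langle p,U^{\otimes t}\rangle$, where $p_{I_1\cdots I_t}=\Tr(A_{I_1}^\top A_{I_2}\cdots A_{I_{t-1}}^\top A_{I_t})$. With $W=\sum_IA_I\otimes A_I$, an $N^2\times N^2$ matrix,
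\[
 \|p\|_2^2=\Tr(W^\top W)^{t/2}\le N^2\|W\|_{\mathrm{op}}^t .
\]
Taking the first $a$ matrices in~\eqref{eq:Lambda} to be $I/\sqrt N$ shows that $\|W\|_{\mathrm{op}}\le N^{a/2}\Lambda(A)^2$. Hence
\[
 |\pE\,y_1^\top By_2|\le\|p\|_2^{1/t}\,|U|_t\le N^{a/4+1/t}\Lambda(A)\,|U|_t .
\]
By~\eqref{eq:moment}, the claim holds with $k=2^at$.

\paragraph{The inductive step.}
Let $r\ge1$. Write $u$ for the list $u_1,\dots,u_a$, and put
\[
 v=A(u,\cdot,y_2,\dots,y_{r+2}),\qquad\theta=N^{a/4+(r-1)/8+\eps}\Lambda(A).
\]
Apply Cauchy--Schwarz and then the case $(a+1,r-1)$. For some $k_1$,
\begin{equation}\label{eq:step1}
 \bigl(\pE\langle y_1,v\rangle\bigr)^2\le\pE\|v\|^2=\pE A(u,v,y_2,\dots,y_{r+2})
 \le N^{1/4}\,\theta\,|v|_{k_1}\prod_i|u_i|_{k_1}.
\end{equation}

It remains to bound $|v|_{k_1}$. Choose a real unit vector $\psi$ with $|v|_{k_1}^{k_1}=\pE\langle\psi,v^{\otimes k_1}\rangle$. Let $A'$ be obtained from $A^{\boxtimes k_1}$ by inserting $\psi$ in argument $a+1$. Then
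\[
 |v|_{k_1}^{k_1}=\pE A'\bigl(u_1^{\otimes k_1},\dots,u_a^{\otimes k_1},y_2^{\otimes k_1},\dots,y_{r+2}^{\otimes k_1}\bigr).
\]
Taking $X_{a+1}=\psi\psi^\top$ in~\eqref{eq:Lambda} and using Theorem~\ref{thm:mult}, we get
\[
 \Lambda(A')\le\Lambda(A^{\boxtimes k_1})=\Lambda(A)^{k_1}.
\]
Apply the case $(a,r-1)$ to $A'$ in dimension $N^{k_1}$, and take $k_1$-th roots. For some $k_2$,
\[
 |v|_{k_1}\le\theta\prod_i|u_i|_{k_1k_2}.
\]
Substituting into~\eqref{eq:step1} proves the claim with $k=k_1k_2$.
\end{proof}

Taking $a=0$ and every $y_i=x$ gives the following.

\begin{corollary}\label{cor:sosLambda}
Let $A$ be a $d$-linear form on $\R^n$. For $\pE$ of sufficiently large degree, depending only on $d$ and $\eps$,
\[
 |\pE A(x,\dots,x)|\le n^{(d-2)/8+\eps}\Lambda(A).
\]
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $A$ be the symmetric tensor of $f$. In~\eqref{eq:Lambda}, take positive semidefinite maximizers and diagonalize $X_1,\dots,X_{d-2}$. Each of these has trace at most $\sqrt n$.

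Contracting $A$ with one unit eigenvector of each leaves a matrix $B$ with $\|B\|_{\mathrm{op}}\le\|A\|_\inj$. This matrix contributes $\Tr(B^*X_{d-1}BX_d^\top)\le\|B\|_{\mathrm{op}}^2$, weighted by the product of the eigenvalues. Thus
\[
 \Lambda(A)^2\le n^{(d-2)/2}\|A\|_\inj^2 .
\]
Splitting vectors into real and imaginary parts and using polarization gives $\|A\|_\inj\le2^{d/2}(d^d/d!)\|f\|_{\mathbb S}$. Now apply Corollary~\ref{cor:sosLambda}.
\end{proof}

\section{SoS approximation for \texorpdfstring{$2\to q$}{2-to-q} norms}\label{sec:norm}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Let $a_i\in\R^n$ be the rows of the matrix, and let $\nu$ be its $2\to q$ norm. Put $A=\sum_ia_i^{\otimes q}$. The SoS value of $A(x,\dots,x)$ is at least $\nu^q$. By Corollary~\ref{cor:sosLambda}, it suffices to prove $\Lambda(A)\le\nu^q$.

Let $X$ be a complex matrix with $n$ columns, and let $w_1,w_2,\dots$ be the real and imaginary parts of its rows. The triangle inequality in $\ell_{q/2}$ gives
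\[
 \Bigl(\sum_i\|Xa_i\|^q\Bigr)^{2/q}\le\sum_t\Bigl(\sum_i\langle w_t,a_i\rangle^q\Bigr)^{2/q}\le\nu^2\|X\|_\F^2 .
\]
For square $X$ with $\|X\|_\F\le1$, apply this first to each row vector $(Xa_{i'})^\top$ and then to $X$:
\[
 \sum_{i,i'}|\langle a_i,Xa_{i'}\rangle|^q\le\nu^q\sum_{i'}\|Xa_{i'}\|^q\le\nu^{2q}.
\]
By H\"older's inequality,
\[
 \Lambda(A)^2=\max_{\|X_j\|_\F\le1}\Bigl|\sum_{i,i'}\prod_{j=1}^q\langle a_i,X_ja_{i'}\rangle\Bigr|\le\nu^{2q}.\qedhere
\]
\end{proof}

\begin{thebibliography}{HKP+17}
\small
\bibitem[AF04]{AF04} R.~Alicki and M.~Fannes. Continuity of quantum conditional information. \emph{J. Phys. A} 37, 2004.
\bibitem[AHR26]{AHR} P.~Anderson, S.~B.~Hopkins and A.~Rajaraman. A simple algorithm for Best Separable State. arXiv:2608.10147.
\bibitem[BGG+17]{BGGLT} V.~Bhattiprolu, M.~Ghosh, V.~Guruswami, E.~Lee and M.~Tulsiani. Weak decoupling, polynomial folds and approximate optimization over the sphere. FOCS 2017.
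\bibitem[BH13]{BH13} F.~Brand\~ao and A.~Harrow. Quantum de Finetti theorems under local measurements with applications. STOC 2013.
\bibitem[Bha97]{Bha97} R.~Bhatia. \emph{Matrix Analysis}, Chapter IX. Springer, 1997.
\bibitem[BKS17]{BKS17} B.~Barak, P.~Kothari and D.~Steurer. Quantum entanglement, sum of squares, and the log rank conjecture. STOC 2017.
\bibitem[BRS11]{BRS11} B.~Barak, P.~Raghavendra and D.~Steurer. Rounding semidefinite programming hierarchies via global correlation. FOCS 2011.
\bibitem[Car10]{Car10} E.~Carlen. Trace inequalities and quantum entropy: an introductory course. \emph{Contemp. Math.} 529, 2010.
\bibitem[CEMI26]{CEMI} Conditional entanglement of mutual information is dimension-independent faithful. Preprint, arXiv:2612.41308.
\bibitem[Conj26]{Conj} Exact multiplicativity under conjugate pairing: $\mathsf{QMA}(k)$ parallel repetition, channel norms, and entanglement. Preprint, arXiv:2612.47141.
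\bibitem[CSW12]{CSW12} M.~Christandl, N.~Schuch and A.~Winter. Entanglement of the antisymmetric state. \emph{Comm. Math. Phys.} 311, 2012.
\bibitem[HKP+17]{HKPRSS} S.~B.~Hopkins, P.~Kothari, A.~Potechin, P.~Raghavendra, T.~Schramm and D.~Steurer. The power of sum-of-squares for detecting hidden structures. FOCS 2017.
\bibitem[HLZ10]{HLZ10} S.~He, Z.~Li and S.~Zhang. Approximation algorithms for homogeneous polynomial optimization with quadratic constraints. \emph{Math. Program.} 125, 2010.
\bibitem[HM13]{HM13} A.~Harrow and A.~Montanaro. Testing product states, quantum Merlin--Arthur games and tensor optimization. \emph{J. ACM} 60, 2013.
\bibitem[HT26]{HT26} S.~B.~Hopkins and S.~Tiegel. Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303.
\bibitem[JN12]{JN12} R.~Jain and A.~Nayak. Short proofs of the quantum substate theorem. \emph{IEEE Trans. Inform. Theory} 58, 2012.
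\bibitem[JRS09]{JRS} R.~Jain, J.~Radhakrishnan and P.~Sen. A property of quantum relative entropy with an application to privacy in quantum communication. \emph{J. ACM} 56, 2009.
\bibitem[JWX26a]{JWX} F.~G.~Jeronimo, P.~Wu and H.~Xu. An argmax principle for sum-of-squares relaxations on the sphere. arXiv:2608.02594.
\bibitem[JWX26b]{JWXb} F.~G.~Jeronimo, P.~Wu and H.~Xu. Optimal quantum de Finetti theorems via argmax rounding. arXiv:2608.02590.
\bibitem[So11]{So11} A.~M.-C.~So. Deterministic approximation algorithms for sphere constrained homogeneous polynomial optimization problems. \emph{Math. Program.} 129, 2011.
\end{thebibliography}

\appendix
\section{Auxiliary lemmas}\label{app}

Let $\{F_z\}$ be the basis dual to $\{E_z\}$, so that $\xi=\sum_z\Tr(E_z\xi)F_z$. Since $\sum_zE_z=I$, every $F_z$ has trace one.

\begin{proof}[Proof of Lemma~\ref{lem:IC}]
Put $\Xi=\rho_{QR}-\rho_Q\otimes\rho_R$. Then $\Xi=\sum_zF_z\otimes\Tr_Q(E_z\Xi)$. Pinsker's inequality for the measured state gives
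\[
 \|\Xi\|_1\le O_n(1)\sum_z\|\Tr_Q(E_z\Xi)\|_1\le O_n\Bigl(\sqrt{I(Z_Q:R)}\Bigr).
\]
By Fact~\ref{fact:AF}, there is $\delta=\delta(n,\gamma)>0$ such that $I(Z_Q:R)\le\delta$ implies $I(Q:R)\le\gamma$. In all cases $I(Q:R)\le2\log n$. Take $C_1=2\log n/\delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Choose $0<\eta\le1/2$ so small that every $\cD_\eta(F_z)$ is a state. Then $\cD_\eta$ can be implemented by measuring and preparing $\cD_\eta(F_z)$. By data processing,
\[
 I(W:\cD_\eta Q|R)\le I(W:Z_Q|R).
\]

For a state $\rho$ on $QR$ and $\alpha\in\{\eta,\lambda\}$, put $\Phi_\alpha(\rho)=-H(Q|R)_{\cD_\alpha\rho}$. If $\rho^w$ is the state given $W=w$, then
\[
 I(W:\cD_\alpha Q|R)=\E_w\Phi_\alpha(\rho^w)-\Phi_\alpha(\E_w\rho^w).
\]
It therefore suffices to show that $C_2\Phi_\eta-\Phi_\lambda$ is convex. By continuity, we may compare Hessians at $\rho\succ0$. We use natural logarithms here, which only rescales both functions.

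For $t\in[0,1]$, let $\cJ_\rho(K)=t\rho K+(1-t)K\rho$. This is a positive operator for the Frobenius inner product, and it is monotone in $\rho$. Since $\int_0^1(ta+(1-t)b)^{-1}dt=(\ln a-\ln b)/(a-b)$, the Hessian of $\Tr\rho\ln\rho$ in direction $X$ is $\int_0^1\langle X,\cJ_\rho^{-1}X\rangle\,dt$. So the Hessian of $\Phi_\alpha$ is the integral over $t$ of
\[
 q_\alpha=\langle\cD_\alpha X,\cJ_{\cD_\alpha\rho}^{-1}\cD_\alpha X\rangle-\langle X_R,\cJ_{\rho_R}^{-1}X_R\rangle .
\]

Set $K=I_Q\otimes\cJ_{\rho_R}^{-1}X_R$ and $Y=X-\cJ_\rho(K)$. Neither depends on $\alpha$, and $\Tr_QY=0$. Consequently
\[
 \cD_\alpha X=\alpha Y+\cJ_{\cD_\alpha\rho}(K),\qquad\langle Y,K\rangle=0,\qquad
 \langle K,\cJ_{\cD_\alpha\rho}K\rangle=\langle X_R,\cJ_{\rho_R}^{-1}X_R\rangle .
\]
Expanding gives $q_\alpha=\alpha^2\langle Y,\cJ_{\cD_\alpha\rho}^{-1}Y\rangle$.

Since $\lambda\ge\eta$, we have $\cD_\lambda\rho\succeq(1-\lambda)\cD_\eta\rho$. Hence $q_\lambda\le C_2q_\eta$ for every $t$, with $C_2=\lambda^2/(\eta^2(1-\lambda))$.
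\end{proof}

\end{document}
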